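\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\db}{\overline\partial}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Spectral asymptotics of Pauli operators\\ with random magnetic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the low energy asymptotics of the integrated density of states of the two-dimensional Pauli operator in a random magnetic field with short range correlations. For a Gaussian field with mean $B_0>0$ and integrated covariance $\sigma^2$, the spectral gap above the zero modes is filled by a power tail with exponent $2\pi B_0/\sigma^2$. For $B_0=0$ the tail becomes the singularity $\sigma^2/(4\pi^2|\log E|)$, which is also shown to hold for non-Gaussian fields. A single formula of Planck type covers both regimes. The proof combines an Aharonov--Casher count of exponentially small eigenvalues, valid for arbitrary bounded fields, with dimensional reduction.
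\end{abstract}

\emph{Keywords:} Pauli operator, random magnetic field, density of states, obstacle problem, dimensional reduction, logarithmic capacity

\section{Introduction}

\textbf{1. The Pauli operator.}
Identify $\R^2$ with $\C$ by $z=x_1+ix_2$. Let $B\in L^\infty_{\rm loc}(\R^2)$ be a real magnetic field and let $\Psi\in C^1(\R^2)$ be a real solution of $\Delta\Psi=B$. As in \cite{EV,FP}, the spin components $h^\pm=(-i\nabla-A)^2\mp B$ of the Pauli operator are defined in $L^2(\R^2)$ by the forms
\begin{equation}
\mathfrak h^+[u]=4\int|\db(e^{\Psi}u)|^2e^{-2\Psi},\qquad
\mathfrak h^-[u]=4\int|\partial(e^{-\Psi}u)|^2e^{2\Psi}.
\end{equation}
Up to unitary equivalence they do not depend on the choice of $\Psi$. Complex conjugation turns $h^+$ for the field $B$ into $h^-$ for the field $-B$. For an open square $\Lambda$, let $n^\pm(E;\Lambda)$ be the number of eigenvalues less than $E$ of $h^\pm$ in $\Lambda$ with Dirichlet conditions.

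\textbf{2. Zero modes and the loss of the gap.}
Filonov and Pushnitski \cite{FP}, following Raikov \cite{Ra}, studied fields for which
\begin{equation}\label{psi}
\Psi(x)=B_0|x|^2/4+\Psi_1(x),\qquad B_0>0,
\end{equation}
with $\Psi_1$ bounded. Then $h^+$ has infinitely many zero modes \cite{AC}, and a gap separates them from the rest of the spectrum. Let $v$ be bounded, $v\ge c>0$ on a compact set $K$ with Lipschitz boundary, and $v=0$ elsewhere. It is proved in \cite{FP} that the negative eigenvalues $\lambda_1\le\lambda_2\le\cdots$ of $h^+-v$ satisfy
\begin{equation}\label{cap}
\lim_{n\to\infty}(n!\,|\lambda_n|)^{1/n}=(B_0/2)(\Cp K)^2,
\end{equation}
where $\Cp$ is the logarithmic capacity.

Periodic fields of positive mean have a bounded $\Psi_1$, but typical disordered fields do not. Their flux through a disc of radius $R$ fluctuates by an amount of order $R$, and so does $\Psi_1$. The purpose of this paper is to describe the spectrum near zero for such fields, including those of mean zero.

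\textbf{3. Random fields and spectral asymptotics.}
Let $B=B_0+\xi$, where $B_0\ge0$ and $\xi$ is a measurable stationary random field with
$$
\E\,\xi(x)=0,\qquad \Gamma(x)=\E\,\xi(0)\xi(x),\qquad \sigma^2=\int\Gamma>0.
$$
We consider two classes of fields.

(G) $\xi$ is Gaussian and $\Gamma$ is a Schwartz function.

(F) For some $R_0$, the restrictions of $\xi$ to sets at distance greater than $R_0$ are independent, and $\E\exp(c\sup_{|x|\le1}|\xi(x)|)<\infty$ for some $c>0$.

Class (F) includes Poisson arrays of bounded, compactly supported flux tubes, and randomly shifted lattices of such tubes with bounded i.i.d.\ strengths. The integrated densities of states are
\begin{equation}\label{ids}
N^\pm(E)=\lim_{|\Lambda|\to\infty}\frac{\E\,n^\pm(E;\Lambda)}{|\Lambda|}
=\sup_\Lambda\frac{\E\,n^\pm(E;\Lambda)}{|\Lambda|};
\end{equation}
the limit exists and equals the supremum by Dirichlet bracketing. The difference $N^+-N^-$ is the density $B_0/2\pi$ of zero modes (see \cite{Ue}; we do not use this), so we concentrate on $N^-$. Our main result is the formula
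\begin{equation}\label{law}
N^-(E)=\frac{B_0/2\pi}{E^{-(1+o(1))\,2\pi B_0/\sigma^2}-1},\qquad E\to+0,
\end{equation}
together with its limiting case
\begin{equation}\label{dyson}
N^\pm(E)=\frac{\sigma^2}{4\pi^2|\log E|}\,(1+o(1)),\qquad B_0=0.
\end{equation}
The exact statements are in Section~2.

The proof has three stages. First, for an arbitrary field, the eigenvalues below $e^{-2T}$ are counted by the negative flux which cannot be removed by adding to $\Psi$ a function of oscillation $T$. Secondly, the density of this flux is the pressure on one of two walls, at distance $T$, which confine a membrane loaded by the force $-B$. Thirdly, the height of the membrane at one point obeys, asymptotically, an explicit Gibbs law on the real line. This is an instance of the dimensional reduction of Parisi and Sourlas \cite{PS}.

The low energy density of states in a random magnetic field was considered by Casher and Neuberger \cite{CN}. In the physics literature the question also appears as that of the Dirac spectrum of the quenched Schwinger model, for which there is analytic and numerical evidence of a divergent density at zero \cite{Sm,DHNS}. Fields depending on one coordinate were treated in \cite{CGL}. Rigorous lower bounds for some fields of mean zero are due to Ueki \cite{Ue}. For random electric potentials and a constant magnetic field, an exact tail was found by Erd\H os \cite{Er}. Formula \eqref{dyson} is a two-dimensional counterpart of Dyson's singularity $|\log E|^{-2}$ for disordered chains \cite{Dy}. We know of no earlier statement of \eqref{law} or \eqref{dyson}.

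\textbf{4. The reduced flux and the obstacle problem.}
Write $t_\pm=\max(\pm t,0)$. For a square $\Lambda$ and $H>0$, define the \emph{reduced flux}
\begin{equation}\label{Phi}
\Phi(B,H)=\inf_w\frac1{2\pi}\int_\Lambda(B-\Delta w)_-\,,
\end{equation}
where $w\in C(\overline\Lambda)$ is real, $\Delta w\in L^\infty(\Lambda)$ and $\osc w\le H$.

Let $w$ minimise $\int_\Lambda(\frac12|\nabla w|^2+Bw)$ over $w\in H_0^1(\Lambda)$ with $0\le w\le H$. We call $w$ the \emph{obstacle solution} for $(B,H)$. It is classical \cite[Chapter 5]{Ro} that $\Delta w\in L^\infty$ and
\begin{equation}\label{obs}
B-\Delta w=|B|1_{\{w=0\}}-\nu,\qquad \nu=|B|1_{\{w=H\}}.
\end{equation}
Odd reflection in the sides of $\Lambda$ and interior estimates give
\begin{equation}\label{grad}
|\nabla w|\le C(H+\|B\|_{L^\infty(\Lambda)})
\end{equation}
with an absolute constant $C$.

The obstacle solution attains the infimum in \eqref{Phi}, that is, $2\pi\Phi(B,H)=\int\nu$. To see this, it is enough to consider competitors with $c\le w'\le H-c$, $c>0$. Let $\chi$ be smooth and non-decreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[c,\infty)$. Integration by parts gives $\int\chi(w-w')\Delta(w-w')\le0$. Hence
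$$
\int\chi(w-w')(B-\Delta w')\le\int\chi(w-w')(B-\Delta w)=-\int\nu ,
$$
as required.

\section{Main results}

Put $\kappa=\sigma^2/4\pi$ and
$$
\Pi(b,H)=\Bigl(2\pi\int_0^{H/\kappa}e^{bt}dt\Bigr)^{-1}.
$$
Thus $2\pi\Pi(b,H)=b/(e^{bH/\kappa}-1)$ for $b\ne0$, and $2\pi\Pi(0,H)=\kappa/H$.

\textbf{1. Gaussian fields.}
\begin{theorem}\label{th1}
Assume {\rm(G)} and fix $b_*>0$. Then, uniformly in $0\le B_0\le b_*$,
$$
N^-(E)=\Pi\bigl(B_0,\tfrac12|\log E|\,(1+o(1))\bigr),\qquad E\to+0.
$$
In particular, \eqref{dyson} holds for $B_0=0$, and for each fixed $B_0>0$
$$
\lim_{E\to+0}\frac{\log N^-(E)}{\log E}=\frac{2\pi B_0}{\sigma^2}.
$$
\end{theorem}

\textbf{2. Non-Gaussian fields.}
\begin{theorem}\label{th2}
Assume {\rm(F)} and fix $b_*>0$. Then, uniformly in $0\le B_0\le b_*/|\log E|$,
$$
N^-(E)=\Pi\bigl(B_0,\tfrac12|\log E|\bigr)(1+o(1)),\qquad E\to+0.
$$
In particular, \eqref{dyson} holds for $B_0=0$.
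\end{theorem}
This does not extend to all fixed $B_0>0$: if $\inf B>0$, then $h^-\ge2\inf B$ and there is a gap.

\textbf{3. Arbitrary fields.}
Both theorems rest on the following deterministic result.
\begin{theorem}\label{th3}
There are absolute constants $C$, $T_0$ with the following property. Let $T\ge T_0$ and put
$$
\e=T^{-2},\qquad S=C\log^6T,\qquad \eta=C/\log T.
$$
For every square $\Lambda$ of side at least $T^2$ and every field with $|B|\le T^2$ in $\Lambda$,
$$
(1-\eta)\,\Phi(B+\e,T+S)\le n^-(e^{-2T};\Lambda)\le(1+\eta)\,\Phi(B-\e,T-S).
$$
\end{theorem}
For a fixed smooth field of variable sign, multiplied by a large parameter, the lowest eigenvalue was estimated in \cite{HKP}. In the same regime, on compact surfaces, a Weyl law for exponentially small eigenvalues was proved in \cite{SV,HSV}, and the idea that such eigenvalues are counted by an obstacle problem comes from there. Theorem~\ref{th3} requires no smoothness and is uniform in the field and in the size of the square. We need this because the relevant squares are exponentially large in $T$.

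\textbf{4. Compactly supported perturbations.}
The capacity asymptotics of \cite{FP} survives the closing of the gap.
\begin{theorem}\label{th4}
Let $v$ be as in the Introduction. Then \eqref{cap} holds whenever \eqref{psi} is satisfied with $\Psi_1(x)=o(|x|^2)$. Under {\rm(G)} or {\rm(F)}, with $B_0>0$, such a $\Psi$ exists almost surely.
\end{theorem}

\section{Proof of Theorems \ref{th1}, \ref{th2} and \ref{th4}}

Theorem~\ref{th3} is proved in Section~4. In this section and in Section~5 we write
$$
E=e^{-2T},\quad L=T^T,\quad \Lambda=(-L/2,L/2)^2,\quad
\overline\Phi(b,H)=L^{-2}\,\E\,\Phi(b+\xi,H),
$$
and let $T\to\infty$.

\emph{Proof of Theorem \ref{th1}:}
Cover the plane by the translates of $\Lambda$ along the square lattice of step $L(1-1/T)$. Take a subordinate partition with $\sum\chi_j^2=1$ and $\sum|\nabla\chi_j|^2\le CT^2/L^2\le E/2$. The identity
$\sum\mathfrak h^-[\chi_ju]=\mathfrak h^-[u]+\sum\|u\nabla\chi_j\|^2$,
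the minimax principle and \eqref{ids} give
$$
(1-1/T)^2N^-(E/2)\le L^{-2}\,\E\,n^-(E;\Lambda)\le N^-(E).
$$

Under (G) or (F), the event $M:=\sup_\Lambda|B|>T^2$ has probability at most $CL^2e^{-cT^2}$, and $\E M^4\le CL^2$. If $\Psi$ is the logarithmic potential of $B1_\Lambda$, then $|\nabla\Psi|\le CLM$. Comparison with the Dirichlet Laplacian therefore gives $n^-(1;\Lambda)\le CL^4(1+M)^2$. Also $\Phi(B\pm\e,H)\le L^2(1+M)$. By the Cauchy--Schwarz inequality the event $M>T^2$ is negligible, and Theorem~\ref{th3} yields
\begin{equation}\label{red}
\begin{split}
N^-(E)&\ge(1-o(1))\,\overline\Phi(B_0+T^{-2},T+S)-L^{-1},\\
N^-(E/2)&\le(1+o(1))\,\overline\Phi(B_0-T^{-2},T-S)+L^{-1}.
\end{split}
\end{equation}
The probabilistic input is the next lemma, proved in Section~5.

\begin{lemma}\label{lm1}
Assume {\rm(G)} and fix $b_*\ge1$. Then $\overline\Phi(b,H)=\Pi(b,H+o(T))$, uniformly in $-T^{-2}\le b\le b_*$ and $T/2\le H\le2T$.
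\end{lemma}

For such $b$, and for $H$ comparable to $T$,
\begin{equation}\label{abs}
\Pi\ge e^{-CT},\qquad |\partial_b\log\Pi|\le CT,\qquad -\partial_H\log\Pi\ge c/T.
\end{equation}
Hence an additive error $L^{-1}$, a shift of $b$ by $T^{-2}$ and a factor $1+o(1)$ can each be absorbed by changing $H$ by $o(T)$. The theorem now follows from \eqref{red} and Lemma~\ref{lm1}. For $N^+$ in \eqref{dyson}, replace $\xi$ by $-\xi$. \qed

\emph{Proof of Theorem \ref{th2}:}
Let $\xi'$ be a Gaussian field with covariance in $C_0^\infty$ and with the same $\sigma^2$. It satisfies both (G) and (F), and we may use the same $R_0$ for $\xi$ and $\xi'$. Write $\varphi_r=r^{-2}\varphi(\cdot/r)$ and $\|X\|_4=(\E X^4)^{1/4}$. Fix a small $\eta>0$.

\textbf{1. Coupling.}
We claim that $\xi$ and $\xi'$ have a joint law, invariant under some lattice $\ell\mathbb Z^2$, such that $\zeta=\xi-\xi'$ satisfies
\begin{equation}\label{small}
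\limsup_{r\to\infty}\ \sup_x\ r\|\zeta*\varphi_r(x)\|_4\le\eta\|\varphi\|_{L^2},\qquad\varphi\in C_0^\infty .
\end{equation}
Tile the plane by squares $Q_j$ of side $\ell$. Let $I_j$, $I_j'$ be the integrals of $\xi$, $\xi'$ over the concentric squares of side $\ell-2R_0$. Each of the two families is i.i.d. By the central limit theorem for finitely dependent fields, $I_j/\ell$ and $I_j'/\ell$ converge in law to $N(0,\sigma^2)$ as $\ell\to\infty$, and their variances converge too. So the pairs $(I_j,I_j')$ can be taken i.i.d.\ with $\E|I_j-I_j'|^2=o(\ell^2)$. Given these pairs, sample $\xi$ and $\xi'$ independently from their conditional laws.

Put $\bar\xi=I_j/\ell^2$ and $\bar\xi'=I_j'/\ell^2$ on $Q_j$. Each of the fields $\xi-\bar\xi$, $\bar\xi-\bar\xi'$, $\bar\xi'-\xi'$ is centred and finitely dependent, and its asymptotic variance $s^2$ per unit area tends to zero as $\ell\to\infty$. Its convolution with $\varphi_r$ has variance $r^{-2}(s^2\|\varphi\|_{L^2}^2+o(1))$ and fourth cumulant $O(r^{-6})$. This proves \eqref{small} for large $\ell$.

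\textbf{2. Removing the difference.}
Let $\langle\cdot\rangle$ denote the expectation averaged over a period. For large $T$ we construct $u$ with
\begin{equation}\label{u}
|u|\le C\eta T,\qquad\langle|\zeta-\Delta u|\rangle\le C\eta/T,
\end{equation}
where $C$ does not depend on $\eta$. Fix a radial $\varphi\in C_0^\infty$ with $\int\varphi=1$. By Newton's theorem there are compactly supported $\psi\in C^\infty$ and $\omega\in L^1$ with $\Delta\psi=\varphi_{1/2}-\varphi$ and $\Delta\omega=\delta_0-\varphi$. Let $r_j=2^{-j}T$, and choose $J$ with $r_*\le r_J<2r_*$, where $r_*$ is large and independent of $T$. Then
$$
\zeta=\zeta*\varphi_T+\sum_{j=0}^J\Delta u_j,\qquad
u_j=r_j^2\,\zeta*\psi_{r_j}\ \ (j<J),\qquad u_J=r_J^2\,\zeta*\omega_{r_J}.
$$
By \eqref{small}, $\|\zeta*\varphi_T\|_4\le C\eta/T$, and for $j<J$ we have $\|u_j\|_4\le C\eta r_j$ and $\|\Delta u_j\|_4\le C\eta/r_j$. For $j=J$ both norms are $O(1)$.

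Let $t_j=2^{-j/2}\eta T$. Take a smooth odd non-decreasing $\theta_j$, concave on $[0,\infty)$, with $\theta_j(s)=s$ for $|s|\le t_j$ and $|\theta_j|\le2t_j$. The function $s-\theta_j(s)$ is a difference of two convex functions $\Theta$ satisfying $|\Theta'(s)|\le1_{\{|s|>t_j\}}$. For each of them,
$$
\langle\Delta\Theta(u_j)\rangle=0,\qquad \Delta\Theta(u_j)\ge-|\Delta u_j|\,|u_j|^3/t_j^3 .
$$
Hence $\langle|\Delta(u_j-\theta_j(u_j))|\rangle\le4\langle|\Delta u_j||u_j|^3\rangle/t_j^3$. By H\"older's inequality this is at most $C\eta2^{-j/2}/T$ for $j<J$, and is $O(T^{-3/2})$ for $j=J$. So $u=\sum\theta_j(u_j)$ satisfies \eqref{u}.

\textbf{3. Conclusion.}
Let $\overline\Phi{}'$ refer to $\xi'$. Adding $\pm u$ to the trial functions in \eqref{Phi} gives
$$
\overline\Phi{}'(b,H+C\eta T)-C\eta/T\le\overline\Phi(b,H)\le\overline\Phi{}'(b,H-C\eta T)+C\eta/T .
$$
When $bT$ is bounded, $\Pi(b,T)$ is comparable to $1/T$. Apply Lemma~\ref{lm1} to $\xi'$, use \eqref{red} for $\xi$, and let $\eta\to0$. \qed

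\emph{Proof of Theorem \ref{th4}:}
Let $F_b$ be the space of entire functions in $L^2(e^{-b|z|^2/2})$, and let $s_1(b)\ge s_2(b)\ge\cdots$ be the eigenvalues of the form $\int v|f|^2$ in $F_b$. By \cite[Lemma 3.1 and Remark 1.1]{FP},
\begin{equation}\label{fp}
(n!\,s_n(b))^{1/n}\to(b/2)(\Cp K)^2 .
\end{equation}
If $b<B_0$ and $f\in F_b$, then $fe^{-\Psi}$ is a zero mode of norm at most $C\|f\|_{F_b}$. Hence $|\lambda_n|\ge c\,s_n(b)$.

Now let $b>B_0$. For $u=fe^{-\Psi}$ in the form domain, put $\alpha=e^{-\Psi}\db f$ and
$$
f_1(z)=\frac1\pi\int\frac{e^{B_0\bar y(z-y)/2}}{z-y}\,e^{\Psi(y)}\alpha(y)\,dy ,
$$
where $dy$ is area measure. Since $\Psi_1(y)=o(|y|^2)$, the kernel of the map $\alpha\mapsto f_1e^{-b|z|^2/4}$ is bounded by $C|z-y|^{-1}e^{-c(|z|^2+|y|^2)}$. So this map is compact in $L^2$. The function $f-f_1$ is entire, and $\|f-f_1\|_{F_b}\le C(\|u\|+\|\alpha\|)$. Imposing a fixed number $k$ of linear conditions on $\alpha$ and $n-1$ conditions on $f-f_1$, we get for large $n$
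$$
\int v|u|^2\le\|\alpha\|^2+Cs_n(b)(\|u\|^2+\|\alpha\|^2)\le\mathfrak h^+[u]+Cs_n(b)\|u\|^2 .
$$
Thus the negative spectrum is discrete and $|\lambda_{n+k}|\le Cs_n(b)$. Letting $b\to B_0$ in \eqref{fp} gives \eqref{cap}.

For a random field, take $\psi$, $\omega$ as above, put $u_j=4^j\xi*\psi_{2^j}$, and set
$$
\Psi_1(x)=\xi*\omega(x)+\sum_{j\ge1}\bigl(u_j(x)-u_j(0)-x\cdot\nabla u_j(0)\bigr).
$$
We have $\|\nabla^ku_j(x)\|_4\le C_k2^{j(1-k)}$. By Sobolev's inequality the same bound holds for the supremum over a square of side $2^j$. Hence the supremum of the $j$th term over $|x|\le R$ has expectation at most $C\min(R,2^{-j}R^2)$, and that of $\xi*\omega$ at most $CR$. So the series converges, $\Delta\Psi_1=\xi$, and $\E\sup_{|x|\le R}|\Psi_1|\le CR\log R$ for $R\ge2$. The Borel--Cantelli lemma along $R=2^i$ gives $\Psi_1=o(|x|^2)$. \qed

\section{Proof of Theorem \ref{th3}}

Constants in this section are absolute. Write $\|f\|_\phi^2=\int|f|^2e^{2\phi}$. The substitution $u=e^\Psi\bar f$ shows that $n^-(e^{-2T};\Lambda)$ is the largest dimension of a subspace of $H_0^1(\Lambda)$, or equivalently of $C_0^\infty(\Lambda)$, whose non-zero elements satisfy
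\begin{equation}\label{var}
2\|\db f\|_\Psi<e^{-T}\|f\|_\Psi .
\end{equation}
Let $\Delta\phi$ be bounded. The identity $h^-=h^++2B$ gives $2\|\db f\|_\phi^2\ge\int|f|^2e^{2\phi}\Delta\phi$ for $f\in C_0^\infty$. This inequality and its dual are the estimates of Carleman and H\"ormander \cite{Ho}. For an open set $\Omega\subset\Lambda$ we use them in the following form.

(C) If $\Delta\phi\ge\e/2$ in $\Omega$, then $\|f\|_\phi\le2T\|\db f\|_\phi$ for all $f\in C_0^\infty(\Omega)$.

(H) If $\Delta\phi\le-\e/2$ in $\Omega$, then $\db g=\alpha$ has a solution in $\Omega$, linear in $\alpha$, with $\|g\|_\phi\le2T\|\alpha\|_\phi$. The norms are taken over $\Omega$.

\textbf{1. Replacing flux by zeros.}
The next lemma is a multiscale form of the averaging device of Berndtsson and Ortega-Cerd\`a \cite{BO}. Put $a=\log T$, $\rho=T^{-5}$ and $S_0=C_0a^6$, with $C_0$ large. We shall take $S=10S_0$.

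\begin{lemma}\label{lm2}
Let $0\le\nu\le2T^2$ in $\Lambda$. There exist a decomposition $\nu=\nu'+\nu''$ into non-negative parts, disjoint discs $D(z_j,3\rho)\subset\Lambda$, polynomials $P_\pm=\prod(z-z_j)^{k_j^\pm}$ with $k_j^\pm\le a^2$, and functions $v'$, $v^\pm$, such that in $\Lambda$:

{\rm(i)} $-S_0\le v'\le0$ and $\nu'-\e/2\le\Delta v'\le\nu'$;

{\rm(ii)} $\Delta(v^\pm+\log|P_\pm|)$ is bounded, and $\pm\bigl(\Delta(v^\pm+\log|P_\pm|)-\nu''\bigr)\ge0$;

{\rm(iii)} $v^\pm\ge-S_0$ everywhere, and $v^\pm\le S_0$ outside the discs $D(z_j,\rho)$;

{\rm(iv)} $|2\pi\deg P_\pm-\int\nu''|\le Ca^{-1}\int\nu''$;

{\rm(v)} $\nu(z_j)>0$ whenever $k_j^->0$.
\end{lemma}

\begin{proof}
Divide $\Lambda$ into squares of side $\ell_0\in[T^2,2T^2]$. Let $\nu'$ be the part of $\nu$ on the squares of mass at most $a^2$, and let $\nu''=\nu-\nu'$. Subdivide the other squares dyadically, stopping as soon as the mass is at most $a^2$. This gives cells $Q_j$ of side $\ell_j\ge1/T$ and mass $m_j\le a^2$, which belong to at most $Ca$ generations. In each generation at most $a^{-2}\int\nu''$ squares are split. So there are at most $Ca^{-1}\int\nu''$ cells.

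The points of $Q_j$ within $3\rho$ of its boundary carry mass less than $1$. If $m_j\ge1$, choose $z_j$ in the rest of $Q_j$ with $\nu(z_j)>0$. Otherwise let $z_j$ be the centre of $Q_j$. Put
$$
k_j^+=\lceil(1+2/a)^2m_j/2\pi\rceil,\qquad k_j^-=\lfloor(1-2/a)^2m_j/2\pi\rfloor .
$$
Then (iv) and (v) hold.

Let $\beta_R=(\pi R^2)^{-1}1_{D(0,R)}$. Define $K_R(z)=\log(|z|/R)+\frac12(1-|z|^2/R^2)$ for $|z|\le R$, and $K_R=0$ elsewhere. Then $K_R\le0$ and $\Delta K_R=2\pi(\delta_0-\beta_R)$. Set
$$
v'=\frac1{2\pi}K_{\ell_0}*\nu',\qquad
v^\pm=\sum_j\Bigl(\frac1{2\pi}K_{a\ell_j}*(\nu1_{Q_j})-k_j^\pm K_{(a\pm2)\ell_j}(\cdot-z_j)\Bigr).
$$
Splitting the convolution integrals at distance $1/T$ shows that each of them is bounded by $Ca^3$. Since $\beta_{\ell_0}*\nu'\le Ca^2T^{-4}\le\e/2$, we get (i). The term $-k_j^\pm K_{(a\pm2)\ell_j}(\cdot-z_j)$ is non-negative, and is at most $Ca^3$ outside $D(z_j,\rho)$. A point lies in the supports of at most $Ca^2$ summands from each generation. This gives (iii).

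Finally, $\beta_{a\ell_j}*(\nu1_{Q_j})$ lies between $0$ and $m_j/(\pi a^2\ell_j^2)$. It equals the latter value on $D(z_j,(a-2)\ell_j)$ and vanishes outside $D(z_j,(a+2)\ell_j)$. Therefore
$$
\pm\bigl(2\pi k_j^\pm\beta_{(a\pm2)\ell_j}(\cdot-z_j)-\beta_{a\ell_j}*(\nu1_{Q_j})\bigr)\ge0,
$$
and summation over $j$ gives (ii).
\end{proof}

Since $|B|\le T^2$, in $D_j=D(z_j,3\rho)$ we have $\Psi=\operatorname{Re}\Xi_j+O(1)$ with $\Xi_j$ holomorphic. Fix cutoffs $\chi_j\in C_0^\infty(D(z_j,2\rho))$, equal to $1$ on $D(z_j,\rho)$, with $|\nabla\chi_j|\le C/\rho$.

\textbf{2. Upper bound.}
Let $w$ be the obstacle solution for $(B-\e,T-S)$. Apply Lemma~\ref{lm2} to the corresponding $\nu$ from \eqref{obs}, and put $\phi=\Psi-w+v'+v^+$. As $B-\Delta w\ge\e-\nu$, properties (i) and (ii) give
$$
\Delta(\phi+\log|P_+|)\ge\e/2\quad\text{in }\Lambda.
$$
For $f\in C_0^\infty(\Lambda)$, define
$$
g_j=e^{-\Xi_j}\Bigl(\frac1{\pi z}*(1_{D_j}e^{\Xi_j}\db f)\Bigr),\qquad f_1=f-\sum_j\chi_jg_j .
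$$
In $D_j$ we have $\db g_j=\db f$ and $\|g_j\|_\Psi\le C\rho\|\db f\|_\Psi$, with both norms over $D_j$. Hence $f_1\in C_0^\infty(\Lambda)$ is holomorphic in every $D(z_j,\rho)$, and
$$
\|f-f_1\|_\Psi+\|\db f_1\|_\Psi\le C\|\db f\|_\Psi .
$$
Require $f_1$ to vanish to order $k_j^+$ at each $z_j$. These are $\deg P_+$ linear conditions on $f$. Now (C), applied to $f_1/P_+$ with the weight $\phi+\log|P_+|$, gives $\|f_1\|_\phi\le2T\|\db f_1\|_\phi$. We have $\phi\ge\Psi-(T-S)-2S_0$ everywhere, and $\phi\le\Psi+S_0$ on the support of $\db f_1$. Therefore
$$
\|f\|_\Psi\le CTe^{T-S+3S_0}\|\db f\|_\Psi\le2e^T\|\db f\|_\Psi ,
$$
so \eqref{var} fails. By (iv),
$n^-(e^{-2T};\Lambda)\le\deg P_+\le(1+\eta)\Phi(B-\e,T-S)$.

\textbf{3. Lower bound.}
Let $H=T+5S_0$, let $w$ be the obstacle solution for $(B+\e/2,H)$, and apply Lemma~\ref{lm2} to the corresponding $\nu$. The function $w-v'$ has oscillation at most $T+S$, and $B+\e-\Delta(w-v')\ge-\nu''$. Thus $2\pi\Phi(B+\e,T+S)\le\int\nu''$. By (iv), it remains to prove that $n^-(e^{-2T};\Lambda)\ge\deg P_-$.

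Put $\Omega=\{w>0\}$ and $\phi=\Psi-w+v^-$. By \eqref{obs} and (ii),
$$
\Delta(\phi+\log|P_-|)\le-\e/2\quad\text{in }\Omega .
$$
Keep only those $j$ for which $k_j^->0$. Then $w(z_j)=H$ by (v), and $w\ge H-1$ on $D_j$ by \eqref{grad}. For arbitrary polynomials $p_j$ of degree less than $k_j^-$, set
$$
f_0=\sum_j\chi_jp_je^{-\Xi_j},\qquad X^2=\sum_j\int_{D(z_j,\rho)}|p_j|^2 .
$$
Doubling the radius increases the $L^2$ norm of $p_j$ by a factor of at most $2^{a^2}$. Hence $\|\db f_0\|_\Psi\le C\rho^{-1}2^{a^2}X\le e^{S_0}X$. On the support of $\db f_0$ we have $\phi\le\Psi-H+1+S_0$. Apply (H) to $\db f_0/P_-$ with the weight $\phi+\log|P_-|$, and multiply the solution by $P_-$. We obtain $g$ with
$$
\db g=\db f_0\ \text{ in }\Omega,\qquad\|g\|_\phi\le CTe^{-H+2S_0}X .
$$
The function $g$ is holomorphic in $D(z_j,\rho)$ and vanishes at $z_j$ to order at least $k_j^-$.

Let $f=\chi(w)(f_0-g)$, where $\chi$ is smooth, $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Then $f\in H_0^1(\Lambda)$ and $\db f=-g\chi'(w)\db w$. Where $w\le2$ we have $\Psi\le\phi+2+S_0$. So \eqref{grad} gives
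$$
\|\db f\|_\Psi\le CT^3e^{-H+3S_0}X=CT^3e^{-T-2S_0}X .
$$
On the other hand, $fe^{\Xi_j}$ is holomorphic in $D(z_j,\rho)$, and $p_j$ is its Taylor polynomial at $z_j$. By the orthogonality of the powers of $z-z_j$, we get $\|f\|_\Psi\ge cX$. Hence the linear map $(p_j)\mapsto f$ is injective, and \eqref{var} holds on its range, which has dimension $\deg P_-$. \qed

\section{Proof of Lemma \ref{lm1}}

Let $B=b+\xi$, and allow $T/3\le H\le3T$. Constants may depend on $\Gamma$ and $b_*$. Dimensional reduction for white noise was proved rigorously in \cite{KLP,ADG}. We need a version for smooth noise which remains accurate for exponentially rare events. We derive it from a Gaussian integration by parts, which plays the role of the supersymmetry in \cite{PS}.

\textbf{1. Soft walls.}
Let $U_0$ be smooth, with $0\le U_0'\le1$, $U_0=0$ on $[0,H]$, and $U_0'=1$ outside $[-1,H+1]$. Put
$$
\mu=T^{-1/6},\qquad U(s)=L^{-2}s+\mu U_0(s),
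$$
so that $L^{-2}\le U'\le2\mu$. Consider the equation
\begin{equation}\label{eq}
-\Delta w+U(w)=-B\quad\text{in }\R^2 .
\end{equation}
Almost surely $\xi$ is smooth, and it grows at most linearly together with its derivatives. For large $R$, the map $w\mapsto(-\Delta+2\mu)^{-1}(2\mu w-U(w)-B)$ is an order preserving contraction in the norm $\sup|w(x)|/(R^2+|x|^2)$. Hence \eqref{eq} has a unique solution of at most quadratic growth. This solution is smooth and stationary, and it obeys the comparison principle. In particular,
\begin{equation}\label{mom}
|w|\le(-\Delta+L^{-2})^{-1}|B|,\qquad\E\,w(0)^2\le CL^4 .
\end{equation}

Let $q=U'(w)$ and $G=(-\Delta+q)^{-1}$, and let $g_x=G(\cdot,x)$ be the kernel of $G$. It is symmetric and positive, and is dominated by the kernel of $(-\Delta+L^{-2})^{-1}$. This deterministic bound justifies all changes of the order of integration below. Differentiating \eqref{eq} in $x$, and with respect to $\xi$ in a bounded direction $\alpha$, we find
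\begin{equation}\label{der}
\partial_iw=-G\partial_i\xi,\qquad D_\alpha w=-G\alpha,\qquad D_\alpha G=G\,[U''(w)\,G\alpha]\,G ,
\end{equation}
where the bracket acts by multiplication.

\textbf{2. An exact identity.}
Put $g=g_0$, $\gamma=\Gamma*g$ and
$$
Q=\gamma(0)+(\dv G\nabla\gamma)(0).
$$
We claim that for every $F\in C_0^\infty(\R)$,
\begin{equation}\label{ward}
\E\bigl[F(w(0))\,(U(w(0))+b)\bigr]=\E\bigl[F'(w(0))\,Q\bigr].
\end{equation}
Below, $F$ and $F'$ are evaluated at $w(0)$, and $(\cdot,\cdot)$ is the inner product in $L^2(\R^2)$. If $Z$ is a linear functional of $\xi$, Gaussian integration by parts gives $\E[XZ]=\E[D_\alpha X]$ with $\alpha(x)=\E[\xi(x)Z]$, provided that $X$ and $D_\alpha X$ are bounded. Taking $Z=\xi(0)$, we get
\begin{equation}\label{ibp}
\E[F\,\xi(0)]=-\E[F'\,\gamma(0)].
\end{equation}
Next take $Z=\partial_i\xi(y)$ and $X=F\cdot(G\varphi)(y)$ with $\varphi\in C_0^\infty$. In this case $(G\alpha)(x)=(\partial_i\Gamma*g_x)(y)$. Using \eqref{der} and integrating over $y$, we obtain
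$$
\E[F\,(\varphi,\partial_iw)]=\E[F'\,(\varphi,G\partial_i\gamma)]
-\E\Bigl[F\int U''(w(x))\,(G\varphi)(x)\,(g_x,\partial_i\Gamma*g_x)\,dx\Bigr].
$$
The function $\partial_i\Gamma$ is odd, so $(g_x,\partial_i\Gamma*g_x)=0$ and the last term vanishes.

Now replace $\varphi$ by $\partial_i\varphi$, sum over $i$, and let $\varphi\to\delta_0$. For fixed $T$, the field $G\nabla\gamma$ and its Laplacian are bounded by a deterministic constant. So $\dv G\nabla\gamma$ is continuous and bounded, and in the limit
$$
\E[F\,\Delta w(0)]=\E[F'\,(\dv G\nabla\gamma)(0)].
$$
Since $U(w)+b=\Delta w-\xi$, this and \eqref{ibp} prove \eqref{ward}.

\textbf{3. Evaluation of $Q$.}
We show that for every realisation
\begin{equation}\label{Q}
|Q-\kappa|\le C\sqrt\mu .
\end{equation}
Write $\gamma=\sigma^2g+e$ and $Y=G\nabla e$. Since $(-\Delta+q)(xg)=-2\nabla g$, we have $G\nabla g=-\frac12xg$. Hence, for $x\ne0$,
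\begin{equation}\label{split}
\gamma+\dv G\nabla\gamma=-\tfrac12\sigma^2\,x\cdot\nabla g+f,\qquad f=e+\dv Y .
\end{equation}
The function $g+\frac1{2\pi}\log|x|$ is $C^1$ near the origin. So the first term on the right of \eqref{split} tends to $\sigma^2/4\pi=\kappa$ as $x\to0$.

It remains to estimate $f$. We have $-\Delta g_x=\delta_x-qg_x$ and $\int qg_x=1$, so $|\hat g_x(k)|\le2|k|^{-2}$. Since $\Gamma$ is even, $|\hat\Gamma(k)-\sigma^2|\le C\min(1,|k|^2)$. Thus $|\hat e(k)|\le C\min(1,|k|^{-2})$, and
$$
\|e\|_{L^2}\le C,\qquad|Y(x)|\le C\int|\hat g_x(k)|\,|k|\,|\hat e(k)|\,dk\le C .
$$
The energy estimate for $(-\Delta+q)Y=\nabla e$ gives $\|\nabla Y\|_{L^2}\le C\|e\|_{L^2}$, whence $\|f\|_{L^2}\le C$. The same equation gives $\Delta f=\dv(qY)$. In $D(0,r)$, therefore, $f$ is the sum of a harmonic function and the potential of $\dv(qY1_{D(0,r)})$. This potential is continuous and is bounded by $Cr\mu$. By the mean value property,
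$$
|f(0)|\le C(r^{-1}+r\mu).
$$
Taking $r=\mu^{-1/2}$ proves \eqref{Q}.

\textbf{4. The pressure on the upper wall.}
Let $\varrho$ be the law of $w(0)$ and let $\overline Q(s)=\E[Q\mid w(0)=s]$. We choose a version of $\overline Q$ which satisfies \eqref{Q} for all $s$. Identity \eqref{ward} says that $(\overline Q\varrho)'=-(U+b)\varrho$ in the sense of distributions. So $J=\overline Q\varrho$ is a locally Lipschitz function, and $J'=-(U+b)J/\overline Q$. Put
$$
\theta(s)=\int_0^s\frac{ds'}{\overline Q(s')},\qquad W(t)=\int_0^tU(\theta^{-1}(t'))\,dt' .
$$
Then the density of $\theta(w(0))$ is proportional to $e^{-bt-W(t)}$.

The function $W$ is convex and has the minimum $W(0)=0$. Introduce positive random variables $X_\pm$ with $\mathbb P(X_\pm>t)=e^{-W(\pm t)}$. Then
\begin{equation}\label{p}
p:=\E\,U(w(0))_+=\frac{\int_0^\infty W'e^{-bt-W}dt}{\int_\R e^{-bt-W}dt}
=\frac{b}{\E e^{bX_-}/\E e^{-bX_+}-1},
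\end{equation}
where for $b=0$ the last expression means $1/\E(X_++X_-)$.

On $[0,\theta(H)]$ we have $W\le CT^2L^{-2}$. At distance $d\ge C$ from this interval, $W\ge c\mu d^2$. It follows that $\E e^{b_*|X|}\le e^{C/\mu}$ both for $X=X_-$ and for $X=X_+-\theta(H)$. By Jensen's inequality, $\E|X|\le C/\mu$ and $|\log\E e^{\pm bX}|\le C|b|/\mu$. Also $\kappa\theta(H)=H(1+O(\sqrt\mu))$ by \eqref{Q}. Substituting in \eqref{p}, we obtain
\begin{equation}\label{planck}
p=2\pi\,\Pi(b,H+o(T)).
\end{equation}

\textbf{5. Upper bound for the reduced flux.}
Let $\mathcal G$ be the event that $|B(x)|\le T^{2/3}+|x|^2/L^2$ for all $x$. Summing Gaussian tail bounds over unit squares, we see that $\mathcal G$ fails with probability at most $CL^2\exp(-cT^{4/3})$. This is smaller than any power of $1/L$. By \eqref{mom}, the complement of $\mathcal G$ is negligible in the expectations below.

On $\mathcal G$, the function $H+1+\mu^{-1}(T^{2/3}+1+|x|^2/L^2)$ is a supersolution of \eqref{eq}, and its reflection about the level $H/2$ is a subsolution. Hence $-\tau\le w\le H+\tau$ in $\Lambda$, where $\tau=2T^{5/6}$. Use $w$ as a trial function in \eqref{Phi}. Since $B-\Delta w=-U(w)$, we get
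\begin{equation}\label{up}
2\pi\overline\Phi(b,H+2\tau)\le p+L^{-1}.
\end{equation}

\textbf{6. Lower bound for the reduced flux.}
Let $w'$ be the obstacle solution for $(B,H-2)$ in $\Lambda$, with $\nu$ as in \eqref{obs}, and put $u=w-w'-1$. Then $\Delta u\ge U(w)-\nu$. Moreover, $u\ge1$ where $w\ge H$, and $u\le-1$ where $w\le0$. Let $\Theta$ be smooth and convex, with $\Theta=0$ on $(-\infty,-1]$ and $\Theta'=1$ on $[1,\infty)$. Since $0\le U\le HL^{-2}$ on $[0,H]$,
$$
\Delta\Theta(u)\ge\Theta'(u)\Delta u\ge U(w)_+-HL^{-2}-\nu .
$$
Integrate this against a cutoff $\chi\in C_0^\infty(\Lambda)$ with $0\le\chi\le1$, $\int\chi\ge(1-C/T)L^2$ and $\int|\Delta\chi|\le CT$. On $\mathcal G$ we have $0\le\Theta(u)\le CT$, and so
$$
2\pi\Phi(B,H-2)=\int\nu\ge\int\chi\,U(w)_+-CT^2 .
$$
Taking expectations gives
\begin{equation}\label{low}
2\pi\overline\Phi(b,H-2)\ge(1-C/T)\,p-L^{-1}.
\end{equation}
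Finally, apply \eqref{up} with $H-2\tau$ in place of $H$, and \eqref{low} with $H+2$ in place of $H$. Together with \eqref{planck} and \eqref{abs}, these two estimates prove the lemma. \qed

\end{document}
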